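\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[numbers]{natbib}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Var}{\mathrm{Var}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{Multivariate convex regression at the minimax rate in linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an adaptive partitioning method, Convex Envelope Partitioning (CEP), for estimating a Lipschitz convex function of $p$ variables. For every fixed $p$, CEP returns a maximum of hyperplanes in $O(n)$ operations and has squared error $O(n^{-4/(p+4)})$. This is the minimax rate, with no logarithmic loss. The covariate distribution is an arbitrary unknown distribution on a bounded set, and the noise needs only a bounded variance. For $p\ge5$, the best previous polynomial time method took $n^{O(p)}$ operations, lost a power of $\log n$, and required a known covariate density bounded above and below. We also obtain a nearly optimal rate in the $\ell_\infty$ metric, and the rate $n^{-4/(d+4)}$ when the function depends on an unknown subspace of dimension $d$.
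\end{abstract}

\section{Introduction}

Suppose that we observe $n$ independent pairs from the model
$$y=f_0(x)+\epsilon,$$
where $x$ has distribution $P$ on a bounded convex set $\X\subset\R^p$, the noise $\epsilon$ is centered, and $f_0$ is convex and Lipschitz. We want an estimate of $f_0$ that is accurate, fast to compute and itself convex. Error is measured in the $L_2(P)$ norm $\|\cdot\|_P$ and in the $\ell_\infty$ metric.

Hannah and Dunson \cite{HD} proposed Convex Adaptive Partitioning (CAP), which fits hyperplanes on the cells of a data-driven partition and takes their maximum. They report a cost of $O(n\log n\log\log n)$. Their main theorem gives $\ell_\infty$ consistency, assuming that $f_0$ is differentiable, that the noise has an exponential moment, and that the random cells shrink and remain well conditioned. They ask what the rate is, and whether it adapts when $f_0$ depends on a linear subspace. The minimax rate for squared error is $n^{-4/(p+4)}$. For $p\ge5$, the only polynomial time method we know of that comes within logarithmic factors of it is due to Kur and Putterman \cite{KP}.

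In this paper we keep the alternation of splitting and refitting used by CAP, but change both steps. The resulting method, Convex Envelope Partitioning (CEP), has the following properties.
\begin{enumerate}
\item It uses $O(n)$ operations and satisfies $\E\|\hat f_n-f_0\|_P^2=O(n^{-4/(p+4)})$ for every $P$ (Theorem \ref{thm:main}). Both orders are optimal.
\item It is uniformly consistent on the support of $P$, with no assumption on the partition or on differentiability. When $P$ has a density bounded below, its $\ell_\infty$ rate is optimal up to logarithms (Theorem \ref{thm:sup}).
\item Combined with a search over subspaces, it attains $n^{-4/(d+4)}$ when $f_0$ depends on an unknown subspace of unknown dimension $d$. The search takes polynomial time for every $P$, and nearly linear time when the subspace is identifiable (Theorem \ref{thm:adapt}). For statistical query algorithms, the degree of the polynomial must grow with $p$ (Theorem \ref{thm:sq}).
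\end{enumerate}

CEP maintains a convex function $g$ that is meant to lie above $f_0$. It cuts the domain into cells that are small compared with the regions on which $g$ is nearly affine. A convex function below $g$ cannot be far below $g$ at one point of such a cell without being far below on the whole cell. A single test on the residuals therefore decides whether to lower $g$ there, however the covariates are arranged within the cell.

Section \ref{sec:lit} discusses earlier work and Section \ref{sec:alg} defines CEP. Section \ref{sec:theory} proves the bounds on cost and error, Section \ref{sec:select} treats subspaces, and Section \ref{sec:disc} lists what remains open.

\section{Literature Review}\label{sec:lit}

The rate $n^{-4/(p+4)}$ reflects the entropy bound of Bronshtein \cite{Br}. It cannot be improved even when $P$ is uniform and the noise is Gaussian \cite{BGS,KGGS}. Least squares over functions with a limited number of affine pieces attains it up to logarithms \cite{BGS,HW}, but no polynomial time algorithm is known for that fit. The Lipschitz least squares estimator can be computed in polynomial time, but it is suboptimal in moderate dimensions. Its worst-case risk is of order $n^{-2/p}$ for $p\ge5$ and $\sqrt{\log n/n}$ for $p=4$ \cite{KGGS,Wa}. Senapati and Blanchet \cite{SB} reduce its number of constraints while keeping these rates up to logarithms.

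Partitioning methods include the iteration of Magnani and Boyd \cite{MB}, CAP, and the estimator of Bal\'azs \cite{Ba}. The last allows general covariate distributions and has the slower rate of Lipschitz regression, in the intrinsic dimension of the covariates. Aguilera, Forzani and Morin \cite{AFMo} take the convex hull of a smoothed estimate.

The closest result is that of Kur and Putterman \cite{KP}. For $p\ge5$ and a known covariate density bounded above and below, they obtain risk $O(n^{-4/(p+4)}\log^{3p}n)$ in time $n^{O(p)}$. They conjecture that the logarithms are unnecessary for their estimator. Theorem \ref{thm:main} uses a different estimator to remove the logarithms and the assumption on the covariates, and to make the time linear.

Several of our tools are borrowed. The cells are a functional version of Macbeath regions \cite{Ma,ELR}, and Lemma \ref{lem:local} restates their basic properties. Hierarchies of such regions are used to approximate known convex bodies in \cite{AFM,AM}, and we use one data structure from \cite{AFM}. Counting cells through the sum of a point and a slope follows Dudley \cite{Du} and Minty \cite{Mi}. The tests use the median of means \cite{NY}, with levels that depend on the cell in the spirit of \cite{DS}. Iterative refinement of a subspace appears in \cite{HJPS}, and Theorem \ref{thm:sq} uses the pairwise correlation method of \cite{FGRVX}.

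\section{The CEP Algorithm}\label{sec:alg}

Throughout, $I=[-1,1]^p$, and $c,C$ are positive constants that depend only on $p$. We write $|\cdot|$ for the Euclidean or Frobenius norm, and $|\cdot|_1,|\cdot|_\infty$ for the $\ell_1$ and $\ell_\infty$ norms. Set
$$\kappa=\frac1{200(p+1)},\qquad \delta_0=\frac{4p}{\kappa},\qquad \delta_j=(3/4)^j\delta_0 .$$

\subsection{Envelopes and Cells}

The state of the algorithm is a finite set $Z\subset I\times\R$. A pair $(z,t)\in Z$ records the claim $f_0(z)\le t$. For $x\in\R^p$ and $a\in I$, define
$$G(a)=\max_{(z,t)\in Z}(a^Tz-t),\qquad g(x)=\max_{a\in I}\,(a^Tx-G(a)),\qquad \Gamma(x,a)=g(x)+G(a)-a^Tx .$$
The \emph{envelope} $g$ is convex with slopes in $I$, and adding points to $Z$ can only lower it. The gap $\Gamma(x,\cdot)$ is convex on $I$ with minimum $0$. At scale $\delta>0$, let
$$D_{x,\delta}=\{a\in I:\Gamma(x,a)\le\delta\},\qquad \|u\|_{x,\delta}=\delta^{-1}\max_{a,b\in D_{x,\delta}}(a-b)^Tu .$$
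Since $D_{x,\delta}$ is a convex body, $\|\cdot\|_{x,\delta}$ is a norm. We drop the subscript $\delta$ when the scale is clear.

Let $\M$ be the set of matrices $U\Delta$, where $U$ is an upper triangular integer matrix with unit diagonal and $\Delta$ is diagonal with entries in $\{2^i:i\in\mathbb Z\}$. A partition $A_1,\dots,A_K$ of $I$ is \emph{adapted} to $Z$ at scale $\delta$ if each cell has an anchor $z_k\in I$, a matrix $M_k\in\M$ and a hyperplane $\ell_k(x)=\alpha_k+\beta_k^Tx$ with $\beta_k\in I$, such that the following hold.
\begin{enumerate}
\item[\bf P1.] $\|u\|_{z_k}\le\frac\kappa2|M_ku|_\infty\le C_0\|u\|_{z_k}$ for all $u$.
\item[\bf P2.] $|M_k(x-z_k)|_\infty\le2$ for all $x\in A_k$.
\item[\bf P3.] The \emph{labels} $(M_k,\lfloor M_kz_k\rfloor)$ are distinct.
\item[\bf P4.] $\alpha_k\le-G(\beta_k)$ and $\ell_k(z_k)\ge g(z_k)-\kappa\delta$.
\end{enumerate}
Cells may be empty. Section \ref{sec:cost} constructs such a partition and fixes the constant $C_0=C_0(p)$. The \emph{eccentricity} of cell $k$ is
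$$\rho_k=\max\{\delta^{1/2}|M_k|,\ \delta^{-1/2}|M_k^{-1}|\}\ge1 .$$
It is bounded by a constant when the box in P2 is close to a cube of side $\sqrt\delta$.

\subsection{The Algorithm}

Let $J\ge1$ be the number of steps, and write $G_j,g_j$ for the functions defined by $Z_j$.

\paragraph{Convex Envelope Partitioning (CEP)}
\begin{enumerate}
\item {\bf Initialize.} Let $\bar y$ be the mean of the first $\lceil n/2\rceil$ responses. Set $t_0=\bar y+\delta_0/4$, $Z_0=\{(0,t_0)\}$ and $j=0$. From the other observations, form disjoint batches of sizes $n_i=\lfloor n/(4(J-i)^2)\rfloor$ for $0\le i<J$.
\item {\bf Split.} Build a partition adapted to $Z_j$ at scale $\delta=\delta_j$. If $j=J$, go to step 5.
\item {\bf Test.} Set
$$\pi_j=(\delta_J/\delta_j)^{30p},\qquad m=\lceil3200/\delta^2\rceil,\qquad r_k=\lceil\log_2(\rho_k^{2p+1}/\pi_j)\rceil .$$
Cell $k$ is \emph{full} if it contains at least $r_km$ observations of batch $j$. In that case, divide the first $r_km$ of them into $r_k$ blocks of size $m$. \emph{Accept} the cell if the mean of $\ell_k(x_i)-y_i$ exceeds $\delta/2$ in more than half of the blocks.
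\item {\bf Refit.} Form $Z_{j+1}$ by adding $(z_k,\ell_k(z_k)-\delta/3)$ to $Z_j$ for each accepted cell. Increase $j$ and return to step 2.
\item {\bf Stop.} Return $\hat f_n(x)=\max_k\alpha_k+\beta_k^Tx$.
\end{enumerate}

\subsection{Tunable Parameters}

Except in Section \ref{sec:select}, $J$ is the least index with $\delta_J\le n^{-2/(p+4)}$. The only other input is an upper bound $\tau$ on the Lipschitz constant and the noise level. The responses are divided by $\tau$ before fitting, and the output is multiplied by $\tau$.

\section{Theoretical Properties of CEP}\label{sec:theory}

The pairs $(x_i,y_i)$ are i.i.d., and our assumptions are the following.
\begin{enumerate}
\item[\bf A1.] $\X\subset I$ is convex, and $f_0$ is convex and $\tau$-Lipschitz on $\X$.
\item[\bf A2.] $\E[\epsilon\mid x]=0$ and $\E[\epsilon^2\mid x]\le\tau^2$.
\end{enumerate}
Nothing is assumed about the distribution $P$ on $\X$. Cost is counted in operations on real numbers, including elementary functions, the floor function and table lookup.

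\begin{thm}\label{thm:main}
Under {\bf A1} and {\bf A2}, for all $p\ge1$ and $n\ge2$, CEP uses at most $Cn$ operations, returns a maximum of at most $Cn^{p/(p+4)}$ hyperplanes, and satisfies
$$\E\|\hat f_n-f_0\|_P^2\le C\tau^2n^{-4/(p+4)} .$$
\end{thm}

From now on $\tau=1$. We extend $f_0$ to $\R^p$ as $\inf_{z\in\X}\{f_0(z)+|x-z|\}$, which is convex and $1$-Lipschitz. Its conjugate $f_0^*(a)=\sup_x\{a^Tx-f_0(x)\}$ is infinite outside $I$.

We use two standard facts. By John's theorem, a convex body $D\subset\R^p$ satisfies $e+E\subset D\subset e+pE$ for some point $e$ and centered ellipsoid $E$. Also, if a simplex has maximal volume among those with vertices in a compact set, within the affine hull of that set, then all points of the set have barycentric coordinates in $[-1,1]$. Otherwise, exchanging one vertex would increase the volume.

\subsection{Geometry of the Partition}

\begin{lem}\label{lem:local}
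Let $x,u\in\R^p$ and $a,b\in I$.
\begin{enumerate}
\item[(a)] $|(a-b)^Tu|\le\|u\|_x\max\{\delta,\Gamma(x,a),\Gamma(x,b)\}$.
\item[(b)] If $\|u\|_x\le1$, then $|\Gamma(x+u,a)-\Gamma(x,a)|\le\|u\|_x\max\{\delta,\Gamma(x,a)\}$.
\item[(c)] If $\|u\|_x\le1/2$, then $\|\cdot\|_x$ and $\|\cdot\|_{x+u}$ agree within a factor of $2$.
\item[(d)] If $\delta'\le\delta$, then $\|u\|_{x,\delta}\le\|u\|_{x,\delta'}\le(\delta/\delta')\|u\|_{x,\delta}$. If $x\in I$, then $\Gamma(x,a)\le4p$ and $\|u\|_{x,\delta_0}=2|u|_1/\delta_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $a_0$ with $\Gamma(x,a_0)=0$. Let $t\delta$ be the maximum in (a). By convexity, $a_0+(a-a_0)/t$ and $a_0+(b-a_0)/t$ lie in $D_x$, which gives (a).

For (b), note that
$$\Gamma(x+u,a)-\Gamma(x,a)=\max_{b\in I}\{(b-a)^Tu-\Gamma(x,b)\}.$$
Taking $b=a_0$ and using (a) gives the lower bound. The upper bound follows from (a) and $\|u\|_x\le1$.

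In case (c), part (b) shows that $\Gamma(x+u,\cdot)\le2\delta$ on $D_x$ and $\Gamma(x,\cdot)\le2\delta$ on $D_{x+u}$. Now apply (a).

The first inequality of (d) is (a) at scale $\delta'$, and the second follows from $D_{x,\delta'}\subset D_{x,\delta}$. For $x\in I$, the function $\Gamma(x,\cdot)$ is a maximum of affine functions with gradients $z-x\in2I$, so it varies by at most $4p$ on $I$. Hence $D_{x,\delta_0}=I$.
\end{proof}

By P1, P2, P4 and Lemma \ref{lem:local}(b), an adapted partition has $\ell_k\le g$ everywhere and $\Gamma(z_k,\beta_k)\le\kappa\delta$. For $x\in A_k$ it also satisfies
\begin{equation}\label{eq:cell}
\|x-z_k\|_{z_k}\le\kappa,\qquad \Gamma(x,\beta_k)\le g(x)-\ell_k(x)\le2\kappa\delta .
\end{equation}

\begin{lem}\label{lem:dict}
(a) Given an invertible matrix $N$, one can compute in $O(1)$ operations a matrix $M\in\M$ with $|Nu|_\infty\le|Mu|_\infty\le C|Nu|_\infty$ for all $u$.

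(b) Fix an adapted partition, a point $x$ and $t\ge1$. At most $C(p,t)$ anchors satisfy both $\|z_k-x\|_x\le t$ and $t^{-1}\|\cdot\|_x\le\|\cdot\|_{z_k}\le t\|\cdot\|_x$.
\end{lem}

\begin{proof}
(a) By the QR decomposition, $|Nu|=|V\Delta u|$, where $\Delta$ is diagonal with dyadic entries and $V$ is upper triangular with diagonal in $[1,2)$. Subtracting integer multiples of earlier columns from later ones gives $V=WU$, where $U\Delta\in\M$ and $W$ is upper triangular with the same diagonal and all entries in $[0,2)$. Both $W$ and $W^{-1}$ are bounded by $C$. Take $M$ to be $U\Delta$ times a suitable power of $2$.

(b) If $U\Delta$ and $U'\Delta'$ belong to two such anchors, then by P1 the matrix $U'\Delta'(U\Delta)^{-1}$ and its inverse are bounded in terms of $p$ and $t$. Its diagonal is that of $\Delta'\Delta^{-1}$, so boundedly many $\Delta$ occur. When $\Delta'=\Delta$, it is the integer matrix $U'U^{-1}$, so boundedly many $U$ occur for each $\Delta$. Finally $|M_kz_k-M_kx|_\infty$ is bounded. There are thus boundedly many labels, and P3 applies.
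\end{proof}

The next lemma is what removes the logarithms. Its first part shows that we can afford to demand more data from eccentric cells. Its second part shows that the resulting error probabilities are summable over the cells relevant to any one slope.

\begin{lem}\label{lem:count}
A partition adapted at scale $\delta\le\delta_0$ satisfies
$$K\le\sum_k\rho_k\le C\delta^{-p/2},\qquad\qquad \sum_{k:\,a\in D_{z_k}}\rho_k^{-2p-1}\le C\quad\text{for every }a\in I .$$
\end{lem}

\begin{proof}
Take ellipsoids with $e_k+E_k\subset D_{z_k}\subset e_k+pE_k$. Put $F_k=e_k+\frac12E_k$ and $h_k(u)=\max_{b\in E_k}b^Tu$. Then
\begin{equation}\label{eq:john}
2h_k(u)\le\delta\|u\|_{z_k}\le2p\,h_k(u).
\end{equation}
Write the semi-axes of $E_k$ as $s_{ki}\sqrt\delta$ for $1\le i\le p$. By P1 and \eqref{eq:john}, $\rho_k$ agrees with $\max_i\max\{s_{ki},1/s_{ki}\}$ within a constant factor.

Call $k$ and $l$ \emph{linked} if there are $a\in F_k$ and $a'\in F_l$ with $\Gamma(z_l,a)\le6\delta$ and $\Gamma(z_k,a')\le6\delta$. We claim that each $k$ is linked to at most $C$ indices. The function $\psi=\Gamma(z_k,\cdot)-\Gamma(z_l,\cdot)$ is affine with gradient $z_l-z_k$. It is at least $-6\delta$ at $a$, and at most $\delta$ on $a+\frac12E_k\subset D_{z_k}$. Hence $h_k(z_l-z_k)\le14\delta$, and $\|z_l-z_k\|_{z_k}\le28p$. For $b\in D_{z_k}$ it follows that
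$$\Gamma(z_l,b)\le\delta-\psi(b)\le7\delta+28p\delta\le35p\delta .$$
Lemma \ref{lem:local}(a) gives $\|\cdot\|_{z_k}\le35p\|\cdot\|_{z_l}$, and the reverse bound holds by symmetry. Lemma \ref{lem:dict}(b) proves the claim.

Now let $W_k=\{x+a:\|x-z_k\|_{z_k}\le\frac12,\ a\in F_k\}$. Suppose that $x+a=x'+a'$ represents a point of $W_k\cap W_l$. By Lemma \ref{lem:local}(b), $\Gamma(x,a)$ and $\Gamma(x',a')$ are at most $3\delta/2$. Since $(x-x')^T(a-a')=-|x-x'|^2$,
$$\Gamma(x',a)+\Gamma(x,a')=\Gamma(x,a)+\Gamma(x',a')-|x-x'|^2\le3\delta .$$
Using Lemma \ref{lem:local}(b) again, $k$ and $l$ are linked. So no point lies in more than $C$ of the sets $W_k$, and by Lemma \ref{lem:local}(d) these sets lie in a ball of radius $C$.

By \eqref{eq:john}, the ball $\{\|u\|_{z_k}\le\frac12\}$ contains an ellipsoid with the same axes as $E_k$ and semi-axes $\sqrt\delta/(4ps_{ki})$. Therefore
$$\mathrm{vol}(W_k)\ge c\,\delta^{p/2}\prod_i(s_{ki}+1/s_{ki})\ge c\,\delta^{p/2}\rho_k .$$
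Summing over $k$ proves the first assertion.

If $F_k$ meets $F_l$, then $k$ and $l$ are linked, so the sets $F_k$ also have bounded overlap. If $a\in D_{z_k}$ and $\rho_k\le r$, then $F_k$ lies within distance $Cr\sqrt\delta$ of $a$ and has volume at least $c(\sqrt\delta/r)^p$. There are thus at most $Cr^{2p}$ such $k$. Summing over $r=2,4,8,\dots$ proves the second assertion.
\end{proof}

\subsection{Computational Complexity}\label{sec:cost}

We need the following case of \cite[Theorem 1.5]{AFM}. Let $Q\subset\R^{p+1}$ be a polytope given by $N$ halfspaces, and let $0<\eta\le1/2$. In $O(N\log(1/\eta)+\eta^{-p/2-1})$ operations one can build a structure that answers queries in $O(\log(1/\eta))$ operations. It accepts every point of $Q$ and rejects every point farther than $\eta\,\mathrm{diam}(Q)$ from $Q$. (For $p=1$, sorting and binary search suffice.)

Apply this to $Q=\{(a,t):a\in I,\ G(a)\le t\le G(0)+p+1\}$ with $\eta=c\delta$. The function $G$ is $\sqrt p$-Lipschitz and $\mathrm{diam}(Q)\le C$. So bisection in $t$ returns, for any $a\in I$, a value
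\begin{equation}\label{eq:oracle}
\tilde G(a)\in[G(a),\,G(a)+\kappa\delta/2]
\end{equation}
in $O(\log^2(2\delta_0/\delta))$ operations.

\begin{lem}\label{lem:build}
Let $\delta\le\delta_0$ and $|Z|=O(\delta^{-p/2})$. An adapted partition at scale $\delta$ can be built in $O(\delta^{-p/2-1})$ operations. The cell containing any given point can then be found in $O(1)$ operations.
\end{lem}

\begin{proof}
Let $R=2p(p+2)$ and $q=(\delta_0/\delta)^{1/R}$. We build adapted partitions at the scales $\delta_0,\delta_0/q,\dots,\delta_0/q^R=\delta$. At scale $\delta_0$, Lemma \ref{lem:local}(d) allows the single cell $I$, with anchor $0$, the identity matrix and the constant hyperplane $-G(0)$.

To pass from scale $\lambda$ to $\lambda'=\lambda/q$, take a cell with anchor $z$, matrix $M$ and slope $\beta$. Cut the box $|M(x-z)|_\infty\le2$ into a grid of $O(q^p)$ sub-boxes, of side at most $c/q$ in the coordinates $M(x-z)$. In each sub-box that meets $I$, choose a point $z'\in I$. By Lemma \ref{lem:local}(c,d),
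\begin{equation}\label{eq:scales}
\tfrac12\|\cdot\|_{z,\lambda}\le\|\cdot\|_{z',\lambda'}\le2q\|\cdot\|_{z,\lambda}.
\end{equation}

\emph{A hyperplane and a matrix for $z'$.} Let $D'=D_{z',\lambda'}$, and give a slope $b$ the coordinates $M^{-T}(b-\beta)/\lambda$. For $b\in D'$ we have $\Gamma(z,b)\le2\lambda$, so $|(b-\beta)^Tu|\le\lambda|Mu|_\infty$ for all $u$. In these coordinates $D'$ therefore lies in the unit cube. By \eqref{eq:scales} and P1, it has width at least $c/q$ in every direction.

Choose $a_0$ with $\Gamma(z',a_0)=0$ and let $D''=a_0+\frac\kappa2(D'-a_0)$, so that $\Gamma(z',\cdot)\le\kappa\lambda'/2$ on $D''$. The John ellipsoid $e+E$ of $D''$ contains a ball of radius $c/q$. Lay a grid of $O(q^p)$ points on the unit cube, fine enough that each point of $e+E/2$ differs from a grid point by an element of $E/4$. In every direction, the grid points in $D''$ then have width at least $\kappa/(8p)$ times that of $D'$.

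Evaluate $\psi(b)=b^Tz'-\tilde G(b)$ at the grid slopes $b\in I$. Let $\beta'$ be a maximizer, and let $T$ consist of those $b$ with $\psi(b)\ge\psi(\beta')-\kappa\lambda'$. By \eqref{eq:oracle}, $\psi(b)\le g(z')-\Gamma(z',b)$ always, and $\psi\ge g(z')-\kappa\lambda'$ on $D''$. Hence $\beta'^Tx-\tilde G(\beta')$ satisfies P4 at $z'$, the set $T$ contains all grid points of $D''$, and $T\subset D'$.

Find by enumeration a simplex $v_0,\dots,v_p$ of maximal volume in $T$. Then $\|u\|_{z',\lambda'}$ and $\max_i|(v_i-v_0)^Tu|/\lambda'$ agree within a constant factor. Lemma \ref{lem:dict}(a) gives $M'\in\M$ satisfying P1 at $z'$. The constant obtained here does not depend on the constant in P1 at scale $\lambda$. We take $C_0$ to be the larger of this constant and $p$.

\emph{Merging.} Sort all the points $z'$, from all old cells, by their labels $(M',\lfloor M'z'\rfloor)$. Keep one point per label as a new anchor, with its hyperplane. This gives P3. To assign $x$ to a new cell, find its old cell, then its sub-box, and then the anchor $z''$ with the same label as the point $z'$ of that sub-box. By P1 and \eqref{eq:scales},
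$$|M'(x-z')|_\infty\le Cq|M(x-z')|_\infty\le1$$
if the constant in the side length is small enough. Also $|M'(z'-z'')|_\infty\le1$, so P2 holds.

\emph{Cost.} Each scale has $O(\delta^{-p/2})$ cells, by Lemma \ref{lem:count}. Up to logarithmic factors, each cell costs $O(q^p\cdot q^{p(p+1)})=O(\delta^{-1/2})$. Together with the preprocessing for \eqref{eq:oracle}, the total is $O(\delta^{-p/2-1})$. Locating a point takes $R$ table lookups.
\end{proof}

By Lemma \ref{lem:count} and induction, $|Z_j|\le1+C\sum_{i<j}\delta_i^{-p/2}=O(\delta_j^{-p/2})$. So Lemma \ref{lem:build} applies at every step. Each observation is located once, and the total cost of CEP is
\begin{equation}\label{eq:cost}
O(n+\delta_J^{-p/2-1}).
\end{equation}
For the default $J$, the second term is $O(n^{(p+2)/(p+4)})$ and the last partition has $O(n^{p/(p+4)})$ cells. This proves the first two claims of Theorem \ref{thm:main}.

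Let $\tilde f_n$ equal $\ell_k$ on cell $k$ of the last partition. It can be evaluated in $O(1)$ operations, and by \eqref{eq:cell},
\begin{equation}\label{eq:sandwich}
g_J-2\kappa\delta_J\le\tilde f_n\le\hat f_n\le g_J\quad\text{on }I .
\end{equation}

\subsection{Rate of Convergence}

For later use we allow any $J\ge1$, and we weaken A2 to
\begin{equation}\label{eq:weak}
|\E[y\mid x]-f_0(x)|\le\delta_J/20,\qquad \Var(y\mid x)\le2 .
\end{equation}
Fix a step $j<J$, write $\delta=\delta_j$, and let $\Gamma$ and the norms refer to $Z_j$. A full cell \emph{misleads} if, in at least half of its blocks, the mean of $y_i-\E[y_i\mid x_i]$ exceeds $\delta/10$ in absolute value. Condition on the earlier batches and on the covariates of batch $j$. By Chebyshev's inequality, each block does this with probability at most $1/16$. So cell $k$ misleads with conditional probability at most
\begin{equation}\label{eq:mislead}
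2^{r_k}16^{-r_k/2}\le\pi_j\rho_k^{-2p-1}.
\end{equation}
A full cell that does not mislead is accepted if $\ell_k-f_0>0.65\delta$ on $A_k$. It is not accepted if $\ell_k-f_0\le0.35\delta$ on $A_k$.

We first control the event that the envelope falls below $f_0$. Say that a slope $a\in I$ is \emph{violated at step $j$} if $G_j(a)\le f_0^*(a)<G_{j+1}(a)$.

\begin{lem}\label{lem:lower}
We have $G_{j+1}\le G_j+\delta/2$ on $I$. If $a$ is violated at step $j$, then some cell with $a\in D_{z_k}$ misleads. For each fixed $a$, this has probability at most $C\pi_j$.
\end{lem}

\begin{proof}
By P4, a new point $(z_k,t)$ with $t=\ell_k(z_k)-\delta/3$ satisfies
$$a^Tz_k-t\le G_j(a)-\Gamma(z_k,a)+(\tfrac13+\kappa)\delta .$$
This gives the first claim. If $a$ is violated, some accepted cell has $a^Tz_k-t>f_0^*(a)\ge G_j(a)$, and the same inequality shows that $a\in D_{z_k}$. For $x\in A_k$ we have $f_0(x)\ge a^Tx-f_0^*(a)>t+a^T(x-z_k)$. By \eqref{eq:cell},
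$$\ell_k(x)-f_0(x)<\delta/3+(\beta_k-a)^T(x-z_k)\le(\tfrac13+\kappa)\delta\le0.35\delta .$$
Since the cell was accepted, it misleads. The probability bound follows from \eqref{eq:mislead} and Lemma \ref{lem:count}.
\end{proof}

We next show that the envelope makes progress wherever it is too high. This requires only that $p+1$ nonrandom slopes have not been violated.

\begin{lem}\label{lem:upper}
For each $x\in I$ there is a set $T_j(x)\subset I$ of at most $p+1$ slopes, determined by $f_0$, $x$ and $\delta$, with the following property. Suppose that $g_j(x)-f_0(x)\le\delta$, that $G_j\le f_0^*$ on $T_j(x)$, and that the cell containing $x$ is full and does not mislead. Then $g_{j+1}(x)-f_0(x)\le0.7\delta$.
\end{lem}

\begin{proof}
Let $\Gamma_0(b)=f_0(x)+f_0^*(b)-b^Tx$. The set $D^0=\{\Gamma_0\le\delta\}$ is a nonempty compact convex subset of $I$. Let $T_j(x)$ be the vertex set of a simplex of maximal volume in $D^0$, within its affine hull. Let $x\in A_k$. Since $g_{j+1}\le g_j$, we may assume that $g_j(x)-f_0(x)>0.7\delta$.

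Take $x+u\in A_k$. Then $\|u\|_x\le4\kappa$, by \eqref{eq:cell} and Lemma \ref{lem:local}(c). For $v\in T_j(x)$, the hypotheses give $\Gamma(x,v)\le\delta+\Gamma_0(v)\le2\delta$. Lemma \ref{lem:local}(a) then gives $|(v-\beta_k)^Tu|\le8\kappa\delta$. In barycentric coordinates we obtain
$$|(b-\beta_k)^Tu|\le8(p+1)\kappa\delta=0.04\delta\qquad\text{for all }b\in D^0 .$$
Suppose instead that $\Gamma_0(b)=t\delta$ with $1<t<\infty$. Take $b_0\in\partial f_0(x)$. Both $b_0$ and $b_0+(b-b_0)/t$ lie in $D^0$, so $(b-\beta_k)^Tu\le0.08t\delta<\Gamma_0(b)$. Therefore
$$f_0(x+u)-f_0(x)-\beta_k^Tu=\sup_b\{(b-\beta_k)^Tu-\Gamma_0(b)\}\le0.04\delta .$$
With \eqref{eq:cell}, this shows that $\ell_k-f_0>(0.7-2\kappa-0.04)\delta>0.65\delta$ on all of $A_k$. The cell is accepted.

It remains to show that $a^Tx-G_{j+1}(a)\le g_j(x)-0.3\delta$ for every $a\in I$. This is immediate if $\Gamma(x,a)\ge0.3\delta$. Otherwise $a\in D_{z_k}$ by Lemma \ref{lem:local}(b), and the new point gives
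$$a^Tx-G_{j+1}(a)\le\ell_k(x)-\delta/3+(a-\beta_k)^T(x-z_k)\le g_j(x)-(\tfrac13-\kappa)\delta .\qedhere$$
\end{proof}

Call the start \emph{good} if $0\le t_0-f_0(0)\le\delta_0/2$. Since $g_0(x)=t_0+|x|_1$, a good start has $G_0\le f_0^*$ and $g_0-f_0\le\delta_0$ on $I$. For any start, Lemma \ref{lem:lower} gives $g_j-2\delta_j\le g_J\le g_j$ for all $j\le J$. In particular,
\begin{equation}\label{eq:crude}
|\hat f_n-f_0|,\ |\tilde f_n-f_0|\le C+|t_0-f_0(0)|\quad\text{on }I .
\end{equation}

\begin{prop}\label{prop:risk}
Assume {\bf A1} and \eqref{eq:weak}, and condition on a good start. Then the expectations of $\|\hat f_n-f_0\|_P^2$ and $\|\tilde f_n-f_0\|_P^2$ are at most $C(\delta_J^2+\delta_J^{-p/2}/n)$.
\end{prop}

\begin{proof}
By \eqref{eq:sandwich}, it suffices to treat $g_J$. Let $x\sim P$ be independent of the data.

Take $a\in\partial f_0(x)$, so that $f_0(x)-g_J(x)\le G_J(a)-f_0^*(a)$. The right side is at most $0$ if $a$ is never violated, and at most $2\delta_j$ if $a$ is violated at step $j$. By Lemma \ref{lem:lower},
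$$\E(f_0(x)-g_J(x))_+^2\le C\sum_{j<J}\delta_j^2\pi_j\le C\delta_J^2 .$$

For the other side, let $j$ be the first step with $g_{j+1}(x)-f_0(x)>\delta_{j+1}$. Then $g_J(x)-f_0(x)\le\delta_j$. If there is no such step, $g_J(x)-f_0(x)\le\delta_J$. By Lemma \ref{lem:upper}, step $j$ can be the first only if one of three events occurs.
\begin{enumerate}
\item A slope in $T_j(x)$ was violated earlier. This has probability at most $C\sum_{i<j}\pi_i\le C\pi_j$.
\item The cell containing $x$ misleads. This has probability at most $\pi_j$.
\item The cell containing $x$ is not full.
\end{enumerate}
For the third event, condition on the earlier batches. The point $x$ and the $n_j$ covariates of batch $j$ are exchangeable. At most $\sum_kr_km$ of these $n_j+1$ points lie in cells $k$ containing at most $r_km$ of them. Since $r_k\le C(J-j)\rho_k$ and $m\le C\delta_j^{-2}$, Lemma \ref{lem:count} bounds the probability by
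$$\frac{\sum_kr_km}{n_j+1}\le\frac{C(J-j)^3\delta_j^{-2-p/2}}{n}.$$
Hence
$$\E(g_J(x)-f_0(x))_+^2\le\delta_J^2+C\sum_{j<J}\Big(\delta_j^2\pi_j+\frac{(J-j)^3\delta_j^{-p/2}}{n}\Big)\le C\Big(\delta_J^2+\frac{\delta_J^{-p/2}}{n}\Big),$$
because $\delta_j^2\pi_j$ and $\delta_j^{-p/2}$ both decay geometrically in $J-j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Only the risk bound remains. Let $\bar\epsilon$ be the mean noise in $\bar y$. Then $|\bar y-f_0(0)|\le\sqrt p+|\bar\epsilon|$, so the start is good when $|\bar\epsilon|\le1$. By \eqref{eq:crude}, the event $|\bar\epsilon|>1$ contributes at most $C\E\bar\epsilon^2\le C/n$. Now apply Proposition \ref{prop:risk} with $\delta_J\asymp n^{-2/(p+4)}$.
\end{proof}

\subsection{Uniform Consistency}

\begin{thm}\label{thm:sup}
Under {\bf A1} and {\bf A2}, $\hat f_n\to f_0$ in probability, uniformly on the support of $P$. Suppose also that $P\{x':|x'-x|\le r\}\ge\nu r^p$ for some $\nu>0$, all $x\in\X$ and all $r\le1$. Then, with probability at least $1-C/n$,
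$$\sup_{x\in\X}|\hat f_n(x)-f_0(x)|\le C\Big(\frac{\log^3n}{\nu n}\Big)^{1/(p+2)} .$$
\end{thm}

The exponent is optimal. For uniform $P$ and Gaussian noise, the functions $|x|$ and $\max\{|x|,t\}$ are at squared $L_2$ distance of order $t^{p+2}$. They cannot be reliably distinguished when $t=cn^{-1/(p+2)}$.

\begin{proof}
The function $\hat f_n-f_0$ is $(\sqrt p+1)$-Lipschitz. By compactness, the balls of any fixed radius centered in the support have probabilities bounded below. So the first claim follows from Theorem \ref{thm:main}.

For the second claim we may take $n\ge C$. Let $\eta=C_1(\log^3n/(\nu n))^{1/(p+2)}$, with $C_1$ a large constant, and let $j^*$ be the first index with $\delta_{j^*}<\eta$. Since $\nu\le1$, we have $\eta\ge n^{-1/(p+2)}$. Thus $j^*\le J$, and for $j<j^*$,
$$\pi_j\le n^{-30p^2/((p+2)(p+4))}\le n^{-2}.$$
There are at most $Cn$ cells over all steps. So with probability at least $1-C/n$, the start is good and no cell misleads before step $j^*$. On this event, Lemma \ref{lem:lower} gives $G_j\le f_0^*$, and hence $g_j\ge f_0$, for all $j\le j^*$.

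For $j<j^*$, consider the balls of radius $\delta_j/\delta_0$ centered in $\X$. We have $n_j\ge cn/\log^2n$. Apply Chernoff's bound to the balls of half this radius centered on a net of at most $Cn$ points. With probability at least $1-1/n$, for all $j<j^*$, each of the original balls contains at least $cC_1^{p+2}\delta_j^{-2}\log n$ covariates of batch $j$.

By Lemma \ref{lem:local}(c,d) and Lemma \ref{lem:dict}(b), each ball meets at most $C$ cells. By Lemma \ref{lem:count}, $r_km\le C\delta_j^{-2}\log n$. So for $C_1$ large, each ball contains a point $x'\in\X$ that lies in a full cell.

If $g_j-f_0\le\delta_j$ on $\X$, Lemma \ref{lem:upper} gives $g_{j+1}(x')-f_0(x')\le0.7\delta_j$. The Lipschitz property then gives $g_{j+1}-f_0\le0.75\delta_j$ at the center of the ball. By induction, $0\le g_{j^*}-f_0\le\eta$ on $\X$. Finally, $g_{j^*}-2\eta\le g_J\le g_{j^*}$, and \eqref{eq:sandwich} completes the proof.
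\end{proof}

\section{Model Selection and Modifications}\label{sec:select}

We now consider functions that depend on a subspace, and add the following assumption.
\begin{enumerate}
\item[\bf A3.] $\X$ lies in the unit ball, and $f_0(x)=\phi(V_0^Tx)$. Here $\phi$ is convex and $1$-Lipschitz on $\R^d$, and $V_0$ has $d$ orthonormal columns. Also, $\E[e^{|\epsilon|}\mid x]\le3$.
\end{enumerate}
Neither $V_0$ nor $d$ is known. Let $\Pi_0=V_0V_0^T$, and measure distances between orthogonal projections in the operator norm. The identifiability of the subspace is measured by
$$\gamma=\inf_{\Pi\ne\Pi_0}\ \inf_h\ \frac{\|f_0-h\circ\Pi\|_P}{\|\Pi-\Pi_0\|},$$
where $\Pi$ ranges over orthogonal projections of rank $d$ and $h$ over measurable functions.

\subsection{Subspace CEP}

Fix a search width $\Lambda\in[2,n]$ and divide the data into four equal parts. The first part gives a value $\bar y$ that starts every fit below. The \emph{score} of a fit is the mean squared prediction error of $\tilde f_n$ on a validation sample, plus $\delta_J^2$.

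For each $d'=1,\dots,p$, let $\theta_s=2^{-s}$ and let $S$ be the first index with $\theta_S\le n^{-2/(d'+4)}$. Starting from an arbitrary projection of rank $d'$, run the following rounds for $s=1,\dots,S$.
\begin{enumerate}
\item {\bf Generate candidates.} Form a $\theta_s$-net for the projections $VV^T$ of rank $d'$ within distance $\Lambda\theta_s$ of the current one. Orthonormalizing a grid of $p\times d'$ matrices gives such a net with $O(\Lambda^{p^2})$ points.
\item {\bf Fit.} For each candidate, run CEP in dimension $d'$ on the pairs $(V^Tx_i,y_i)$, using the largest $J$ with $\delta_J\ge20\theta_s$. If $s<S$, do this separately on $\lceil2\log_2n\rceil$ fresh subsamples from the second part, each of size $\asymp n/\log^2n$. If $s=S$, do it once, on the third part.
\item {\bf Select.} If $s<S$, score the fits on one more fresh subsample of the same size. The projection of the best fit becomes the current one.
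\end{enumerate}
Finally, score the last-round fits for all $d'$ on the fourth part, and return the convex function $\hat f_n$ of the best one.

\begin{thm}\label{thm:adapt}
Assume {\bf A1}--{\bf A3} with $\tau=1$, and let $n\ge C$. Subspace CEP uses $O(\Lambda^{p^2}n)$ operations. If $\Lambda=n$, or if $\Lambda\ge C\log n/\gamma$, then
$$\E\|\hat f_n-f_0\|_P^2\le Cn^{-4/(d+4)} .$$
\end{thm}

\begin{proof}
The cost follows from \eqref{eq:cost} and the constant cost of evaluating $\tilde f_n$. As in Theorem \ref{thm:main}, we may condition on $|\bar\epsilon|\le1$, at a cost of $C/n$. All starts are then good, and by \eqref{eq:crude} all fits are uniformly within $C$ of $f_0$.

For a fit $h$, put $W=(y-h(x))^2-\epsilon^2$. Then $\E W=\|h-f_0\|_P^2$, and A3 gives $\E|W|^i\le i!\,C^i\|h-f_0\|_P^2$ for $i\ge2$. There are at most $n^C$ fits. By Bernstein's inequality, with probability at least $1-n^{-2}$, all their averages $\bar W$ over a validation sample of size $N$ satisfy
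$$\big|\bar W-\|h-f_0\|_P^2\big|\le\tfrac12\|h-f_0\|_P^2+C\log n/N .$$
The selected fit therefore minimizes $\|h-f_0\|_P^2+\delta_J^2$ up to a constant factor and an additive term $C\log n/N$.

Take $d'=d$, and suppose that $\Pi_0$ lies in the ball searched in round $s$. Some candidate $\Pi=VV^T$ has $\|\Pi-\Pi_0\|\le\theta_s$. Hence $|f_0(x)-f_0(\Pi x)|\le|\Pi_0(x-\Pi x)|\le\theta_s$ on $\X$. The pairs $(V^Tx_i,y_i)$ then satisfy \eqref{eq:weak} with the convex $1$-Lipschitz function $t\mapsto f_0(Vt)$.

If $s<S$, Proposition \ref{prop:risk} bounds the expected loss of each fit for this candidate by $C\theta_s^2\log^2n$. By Markov's inequality and independence, one of these fits has at most twice this loss, except with probability $n^{-2}$. The selected projection $\Pi'$ then satisfies $\gamma\|\Pi'-\Pi_0\|\le C\theta_s\log n$. If $\Lambda\ge C\log n/\gamma$, it follows that $\Pi_0$ lies in the next ball. The first ball contains all projections of rank $d$, and so does every ball if $\Lambda=n$.

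In either case, $\Pi_0$ lies in the last ball with probability at least $1-C/n$. Proposition \ref{prop:risk} then gives a last-round fit whose expected loss plus $\delta_J^2$ is at most $Cn^{-4/(d+4)}$. The selection bound and \eqref{eq:sandwich} finish the proof.
\end{proof}

Thus $\Lambda=n$ gives the adaptive rate in polynomial time for every $P$. The choice $\Lambda=\log^2n$ gives it in nearly linear time, for all large $n$, whenever $\gamma>0$.

The condition $\gamma>0$ holds if $P$ has a density bounded below on a ball of radius $2r$, and the gradients of $f_0$ on the concentric ball $B$ of radius $r$ span the range of $\Pi_0$. To see this, choose a unit vector $u\in\ker\Pi$ such that $v=\Pi_0u$ has $|v|=\|\Pi-\Pi_0\|$. Translation by $tu$ leaves $h\circ\Pi$ unchanged. So for $0\le t\le r$, the norm $\|f_0(\cdot+tv)-f_0\|_{L_2(B)}$ is at most a fixed multiple of $\|f_0-h\circ\Pi\|_P$. If $\gamma=0$, these norms are $o(|v|)$ along a sequence for which $v$ converges and $v/|v|\to e$. Passing to the limit, with Fatou's lemma if $v\to0$, gives $e^T\nabla f_0=0$ almost everywhere on $B$. Since $e$ is a unit vector in the range of $\Pi_0$, this is a contradiction.

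\subsection{A Limit on Fast Adaptation}

One might hope for the adaptive rate in nearly linear time for every $P$. This fails for a broad class of algorithms. A \emph{statistical query algorithm} sees the data only by submitting bounded functions $\varphi(x,y)$. Each answer may be any number within $(\Var\,\varphi/n)^{1/2}$ of $\E\varphi$, which is the standard error of a mean of $n$ observations. Such answers are at least as accurate as those of the oracle in \cite{FGRVX}.

\begin{thm}\label{thm:sq}
Let $p=k^2$ with $k\ge3$. There is a distribution $P$ with the following property for all large $n$. For every statistical query algorithm making at most $\frac14n^{(k-51)/50}$ queries, there are a model satisfying {\bf A1}--{\bf A3} with $d=1$, and valid answers, for which its output has $\|\hat f-f_0\|_P^2\ge cn^{-0.78}$ with probability at least $1/2$.
\end{thm}

The adaptive rate for $d=1$ is $n^{-0.8}$, so attaining it in this model takes $n^{\Omega(\sqrt p)}$ queries for large $p$.

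\begin{proof}
Identify $\R^p$ with the Hermitian $k\times k$ matrices. Let $x=\xi\xi^*$, with $\xi$ uniform on the unit sphere of $\mathbb C^k$. Put $w=n^{-0.13}$ and $\theta=n^{-0.01}$. For a unit vector $u$, define
$$f_u(x)=(w^2-\langle uu^*,x\rangle)_+=(w^2-|u^*\xi|^2)_+ .$$
In model $u$, let $y\in\{-1,1\}$ have conditional mean $f_u(x)$. In the null model, let it have conditional mean $0$. The likelihood ratio is $1+yf_u(x)\ge1/2$.

The variable $|u^*\xi|^2$ has the $\mathrm{Beta}(1,k-1)$ distribution. So $\mathcal E=\|f_u\|_P^2\asymp w^6=n^{-0.78}$. It also follows that a maximal family $\mathcal U$ of unit vectors with pairwise $|u^*u'|^2\le1-\theta^2$ has at least $\theta^{-2(k-1)}=n^{(k-1)/50}$ members.

For distinct $u,u'\in\mathcal U$, the product $f_uf_{u'}$ vanishes unless two orthonormal coordinates of $\xi$ have moduli at most $w$ and $2w/\theta$. These coordinates have a bounded joint density. Hence
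$$0\le\langle f_u,f_{u'}\rangle_P\le Cw^8/\theta^2=Cn^{-1.02}\le1/(4n).$$

Answer each query with its null mean whenever that answer is valid, and with its true mean otherwise. Normalize a nonconstant query to have null mean $0$ and null variance $1$. Its variance in model $u$ is at least $1/2$. So the null answer is invalid for $u$ only if $|\E_0[\varphi\,yf_u]|>(2n)^{-1/2}$. Suppose that this holds for $N$ members of $\mathcal U$. Summing with the appropriate signs and applying the Cauchy--Schwarz inequality gives
$$N^2/(2n)\le N\mathcal E+N^2/(4n),$$
so $N\le4n\mathcal E\le n$.

Fix the internal randomness of the algorithm. It receives only null answers, and so returns the same function, for all but a quarter of $\mathcal U$. The functions $f_u$ are more than $\sqrt{\mathcal E}$ apart, so this output is within $\sqrt{\mathcal E}/2$ of at most one of them. Averaging over $u$ and the internal randomness proves the theorem.
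\end{proof}

\section{Discussion}\label{sec:disc}

In every fixed dimension, and for every bounded covariate distribution, Lipschitz convex regression can be solved at the exact minimax rate by a convex estimator computed in linear time. The rates proved here are for CEP; we have not determined the rate of the original CAP algorithm. Our constants grow rapidly with $p$, and we make no claim about performance at practical sample sizes. Three questions remain.
\begin{enumerate}
\item Do the greedy splits and least squares refits of CAP attain the same rate?
\item Can the logarithms in Theorem \ref{thm:sup} be removed while keeping Theorem \ref{thm:main}?
\item Theorem \ref{thm:sq} concerns statistical queries and a singular covariate distribution. Is adaptation in nearly linear time possible, uniformly in $f_0$, when $P$ has a density bounded above and below?
\end{enumerate}

\end{document}
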